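# Chaotic Mixing in Anosov Torus Maps: A Decay Law for All Times

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the decay of a passive scalar stirred by a smooth area-preserving Anosov map of the 2-torus, up to constant factors that are uniform in time and in the diffusivity $\epsilon$. The initial field need only be smooth and excite a Ruelle resonance, and the stretching may be far from uniform. For generic initial fields, one explicit convex curve joins the constant, superexponential and exponential phases. The superexponential phase is always present, and its duration is proportional to $\log\epsilon^{-1}$. The eigenfunctions have a power-law spectrum and anomalous moments, with exponents given by a topological pressure. The results cover the perturbed cat map of Thiffeault and Childress for all $0<|K|<1$. For small $K$ we prove their formulas for the decay factor and the spectral exponent at leading order, and find the first corrections.

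**A dye stirred by a chaotic flow is drawn into filaments, which disappear once they are thin enough to diffuse. The filaments seen at a given moment were cut from a large-scale pattern some time earlier, and the delay varies from place to place. For a class of strongly chaotic maps, we prove that the fading of that pattern and the distribution of delays together determine the whole history of the mixing.**

## I. Introduction

The decay of a chaotically advected scalar has been described locally, through the statistics of stretching [1, 2], and globally, through eigenfunctions of the advection–diffusion operator [3, 4]. Thiffeault and Childress [5] studied the emergence of an eigenfunction in a cat map perturbed by a wave of small amplitude $K$. Keeping one chain of Fourier modes, they found a decay factor $\mu\simeq K/2$, a power-law spectrum, and a superexponential transient whose duration does not depend on the diffusivity. Their calculation is formal and requires almost uniform stretching.

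For the baker's map and for random flows, the spectral slope has been related to the decay rate and the stretching statistics by asymptotic and physical arguments [4, 6–8]. The idea of weighting a fluid element by the time it takes to reach a given scale comes from work on scalars with a finite lifetime [9]. Our spectral exponents have the form that these theories suggest.

For Anosov maps it is a theorem that the eigenvalues converge to the Ruelle resonances as $\epsilon\to0$ [10–13]. Nontrivial resonances exist for generic analytic perturbations of cat maps [14], and are known exactly in special families [15]. Dissipation sets in after a time of order $\log\epsilon^{-1}$ [16]. For contact Anosov flows, Tao and Zworski [17] bound the scalar above by a decaying exponential times some negative power of $\epsilon$. These results leave open the decay curve, the true prefactor, and the spectrum of the eigenfunction.

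Here we prove matching upper and lower bounds at all times, and deduce all three. To our knowledge, such bounds were not known for any nonlinear Anosov map. Section II states the main estimate and Section III proves it. Sections IV–VI treat the superexponential phase, the exponential phase and the spectrum. Section VII returns to the map of Ref. [5], and Section VIII discusses the results.

## II. Advection–diffusion in an Anosov Map

Let $F$ be a $C^\infty$ area-preserving Anosov diffeomorphism of $\mathbb R^2/\mathbb Z^2$, and let $G=F^{-1}$. A smooth field $\theta$ of zero mean evolves by
$$\theta_n=T^n\theta,\qquad T=H_\epsilon U,\qquad Uf=f\circ G, \tag{1}$$
where $H_\epsilon$ multiplies the mode $e^{2\pi ik\cdot x}$ by $e^{-\epsilon|k|^2}$. The variance is $\sigma^{(n)}=\int|\theta_n|^2$. The example of Ref. [5] is
$$F(x)=Ax+\frac K{2\pi}\sin(2\pi x_1)\binom11,\qquad A=\begin{pmatrix}2&1\\1&1\end{pmatrix}. \tag{2}$$
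The positive constants $c,C$, and those implied by the two-sided comparison $\asymp$, never depend on time, position, diffusivity or resolution.

We first describe the stretching. Let $e_0$ be a unit stable vector at $x$. Write $x_j=G^jx$ for the backward orbit and $DG^j(x)e_0=S_j(x)e_j$, with $S_j>0$ and $|e_j|=1$. Hyperbolicity gives $\nu>1$ such that, for $i\le j$,
$$c\,\nu^{j-i}\le S_j/S_i\le C^{j-i},\qquad \|DG^{j-i}(x_i)\|\le CS_j/S_i. \tag{3}$$
The time taken to compress a unit length to the scale $\ell<1$ is
$$\tau_\ell(x)=\min\{j:S_j(x)\ge1/\ell\}. \tag{4}$$
Its statistics will be expressed through
$$\Gamma(p)=-\lim_{j\to\infty}\frac1j\log\int S_j^{-p}\,dx=-P\bigl(-(1+p)\log S_1\bigr),\qquad Z=\Gamma^{-1}, \tag{5}$$
where $P$ is the topological pressure of $G$. The function $\Gamma$ is analytic and concave, with $\Gamma(0)=0$ and $\Gamma'\ge\log\nu$, and $\Gamma'(0)=\chi$ is the Lyapunov exponent [18]. Hence the inverse function $Z$ is analytic, increasing and convex on $\mathbb R$.

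For smooth $f$ and $g$, the series $\sum_nz^{-n-1}\int g\,U^nf$ continues meromorphically to $z\ne0$ [11]. We call its poles other than $1$ *resonances*. The field $\theta$ *excites* a resonance if that pole occurs for $f=\theta$ and some $g$. The fields that fail to do so form a proper closed subspace. The *leading* resonances are those of largest modulus, $\mu=e^{-\alpha}$.

We observe the scalar at a resolution $r\ge0$, and compare it with its large-scale amplitude:
$$u=H_{r^2}\theta_n,\qquad \ell=(\epsilon+r^2)^{1/2},\qquad a(m)^2=\sum_{|k|\le k_0}|\hat\theta_m(k)|^2. \tag{6}$$
Let $u^*(x)$ be the supremum of the averages of $|u|$ over discs centered at $x$, and write $y_+=\max(y,0)$.

**Theorem.** *Suppose that $\theta$ excites a resonance. There are $k_0$, $\epsilon_0>0$ and $C$ such that, for all $0\le\epsilon\le\epsilon_0$, all $r$ with $0<\ell<1$, all $n\ge0$ and all $x$,*
$$C^{-1}|u(x)|\le a\bigl((n-\tau_\ell(x))_+\bigr)\le Cu^*(x). \tag{7}$$
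*Consequently, for each $1<q<\infty$,*
$$\int|u|^q\,dx\asymp\int a\bigl((n-\tau_\ell(x))_+\bigr)^q\,dx. \tag{8}$$

Equation (8) follows from (7) by the Hardy–Littlewood maximal inequality. The variance is the case $r=0$, $q=2$. When $\theta$ excites a leading resonance, we shall find three phases, separated by
$$n_1=\frac{\log\epsilon^{-1}}{2\chi},\qquad n_2=\tfrac12Z'(2\alpha)\log\epsilon^{-1}. \tag{9}$$
The variance is of order one in the first. Its decay rate rises from $0$ to $2\alpha$ in the second, and stays at $2\alpha$ in the third.

## III. The Concentration Envelope

To prove (7), we pull a short stable segment back until its length is of order one. Averages along the segment then become large-scale measurements of an earlier field.

Fix $\rho>0$ below the modulus of an excited resonance, with no resonance on $|z|=\rho$. Let $D$ be a large integer, depending on $\rho$, and let $|\cdot|_*$ be the $C^{2D+2}$ norm on $[-2,2]$. Test functions $\varphi$ are supported in $(-1,1)$.

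### A. Stretching of a segment

We work in the plane. Given kicks $\omega_0,\dots,\omega_{j-1}$, let $G^j_\omega$ apply the maps $y\mapsto G(y+\omega_i)$ in that order. For a small constant $\delta$, put
$$W_\omega(s)=G_\omega^j(x+\delta se_0/S_j),\qquad \eta=\sum_{i<j}\nu^{-i}|\omega_i|.$$
We claim that, if $\eta S_j\le\delta^2$, then
$$|W_\omega-x_j-\delta se_j|_*\le C\delta^2,\qquad |W_\omega-W_0|_*\le C\eta S_j, \tag{10}$$
with $C$ independent of $\delta$.

Let $y_m(s)$ be the displacement from $x_m$ after $m$ steps. Let $Q_i$ be the remainder in the linearization of $G$ at $x_i$. On the unit ball of $|\cdot|_*$ it satisfies
$$|Q_i(y)-Q_i(y')|_*\le C(|y|_*+|y'|_*)\,|y-y'|_*.$$
Iterating the map gives
$$y_m-\delta s\frac{S_m}{S_j}e_m=\sum_{i<m}\Bigl[DG^{m-i}(x_i)\,\omega_i+DG^{m-i-1}(x_{i+1})\,Q_i(y_i+\omega_i)\Bigr]. \tag{11}$$
Suppose that at each step $i<m$ the left side has norm at most $\delta S_i/S_j$. Since $|\omega_i|\le C\eta S_i$, we have $|y_i+\omega_i|_*\le C\delta S_i/S_j$. By (3), the right side is then bounded by
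$$CS_m\eta+C\delta^2S_mS_j^{-2}\sum_{i<j}S_i\le C\delta^2S_m/S_j.$$
For small $\delta$ this closes the induction and gives the first bound in (10).

For the second, subtract from (11) its version with $\omega=0$. The quantity $\Delta=\max_{m\le j}|y_m^\omega-y_m^0|_*/S_m$ obeys $\Delta\le C\eta+C\delta(\Delta+\eta)$, so $\Delta\le C\eta$.

We call a curve *standard* if it satisfies the first bound in (10) for some point and some unit stable vector at that point.

### B. Function spaces

We use the spaces $\mathcal B=\mathcal B^{D,D}$ and $\mathcal B_w=\mathcal B^{D-1,D+1}$ of Gouëzel and Liverani, with norms $\|\cdot\|$ and $\|\cdot\|_w$. These norms are suprema of integrals of a function and its derivatives along curves tangent to a stable cone field. Standard curves lie in the cones when $\delta$ is small. We fix such a $\delta$, and then take the admissible curves short enough, and their derivative bound large enough, to include the arcs of standard curves. We need the following facts [11, Secs. 2–4 and 7].

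**(a)** Both spaces consist of distributions of finite order and contain $C^\infty$ densely. The inclusion $\mathcal B\subset\mathcal B_w$ is compact. Multiplication by a smooth function is bounded on $\mathcal B$, and $\|\nabla f\|_w\le C\|f\|$.

**(b)** For a standard curve $W$, we have $\left|\int f(W(s))\varphi(s)\,ds\right|\le C\|f\|_w|\varphi|_*$.

**(c)** The spectrum of $U$ on $\mathcal B$ in $|z|\ge\rho$ consists of $1$ and the resonances there. Moreover, $\|U^Nf-\int f\|\le Ce^{-cN}\|f\|$.

**(d)** For some $\delta_1>0$, the operators $U_vf=f(G(\cdot+v))$ with $|v|\le\delta_1$ are uniformly bounded on $\mathcal B$. For small $\epsilon$, the operator $T$ is uniformly bounded on both spaces, and for some $\rho_0<\rho$,
$$\|(T-U)f\|_w\le C\sqrt\epsilon\,\|f\|,\qquad \|T^Nf\|\le C\rho_0^N\|f\|+C^N\|f\|_w. \tag{12}$$

Reference [11] proves (d) for noise of small support. To pass to Gaussian noise, cut the heat kernel off smoothly within radius $\delta_1/2$ and renormalize it. The change in the kernel, and in each of its derivatives, is smaller than any power of $\epsilon$. So is the norm of the resulting error, as an operator from $\mathcal B_w$ to $\mathcal B$ or to $L^\infty$. Thus (d) holds as stated. We take $\delta_1\le\delta^2(1-1/\nu)$.

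The stability theorem of Keller and Liverani [12] now gives one more fact.

**(e)** On compact subsets of $|z|\ge\rho$ that avoid the spectrum of $U$, the resolvent $(z-T)^{-1}$ is uniformly bounded on $\mathcal B$ for small $\epsilon$. It differs from $(z-U)^{-1}$ by $O(\epsilon^c)$ as a map from $\mathcal B$ to $\mathcal B_w$. The total multiplicity near each eigenvalue is preserved.

### C. The large-scale amplitude

We show that, for a suitable $k_0$,
$$\|\theta_m\|\asymp a(m)\asymp a(m+1),\qquad a(m)\ge c\rho^m. \tag{13}$$
Let $\Pi$ be the spectral projector of $T$ for $|z|>\rho$. Integrate $z^m(z-T)^{-1}$ around $|z|=\rho$, and $z^{-N}(z-T)^{-1}$ around the boundary of $\rho<|z|<2$. By (e),
$$\|T^m(1-\Pi)f\|\le C\rho^m\|f\|,\qquad \|\Pi f\|\le C\rho^{-N}\|T^Nf\|.$$
Because $\theta$ excites a resonance, (e) also gives $\|\Pi\theta\|\ge c$. Hence $\|\theta_m\|\ge c\rho^m$. Splitting $\theta_m$ with $\Pi$, we obtain
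$$\|\theta_m\|\le C\rho^{-N}\|\theta_{m+N}\|+C\rho^m\le C\rho^{-N}\|\theta_{m+N}\|. \tag{14}$$
In particular $\|\theta_m\|\asymp\|\theta_{m+1}\|$. Inserting (12) in (14) with $N$ large gives $\|\theta_m\|\le C\|\theta_m\|_w$.

For every $\kappa>0$ there are $k_0$ and $C$ with
$$\|f\|_w\le\kappa\|f\|+C\max_{|k|\le k_0}|\hat f(k)|.$$
Otherwise, compactness would produce a nonzero element of $\mathcal B_w$ whose Fourier coefficients all vanish. Taking $\kappa$ small gives $\|\theta_m\|\le Ca(m)$. The reverse bound follows from (a), and (13) is proved.

### D. Averages along a segment

For smooth $g$ and any kicks with $|\omega_i|\le\delta_1$, we claim that
$$\left|\int[g(W_\omega)-g(W_0)]\varphi\,ds\right|\le C\eta S_j(1+\eta S_j)^C\,\|g\|\,|\varphi|_*. \tag{15}$$
If $\eta S_j\le\delta^2$, interpolate linearly between the two curves. The intermediate curves are standard, so (15) follows from (10), (a), and (b) applied to $\nabla g$.

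Suppose instead that $\eta S_j>\delta^2$. Our choice of $\delta_1$ ensures $\eta\le\delta^2$, so there is a largest $i<j$ with $\eta S_i\le\delta^2$. By (3), the ratio $\beta=S_j/S_i$ satisfies $1<\beta\le C\eta S_j$ and $j-i\le C+C\log\beta$. We can write
$$g(W_\omega(s))=\tilde g(\widetilde W(s/\beta)),\qquad \tilde g=U_{\omega_i}\cdots U_{\omega_{j-1}}g,$$
where $\widetilde W$ is the standard curve constructed with $i$ in place of $j$. By (d), $\|\tilde g\|\le C\beta^C\|g\|$. Rescaling the test function costs another fixed power of $\beta$. Applying (b) separately to the two terms proves (15).

Now let $1\le j\le\tau_\ell(x)$ and $0<\epsilon'\le\ell^2$, and put $w=H_{\epsilon'}UT^{j-1}g$. Then $w(y)$ is the expectation of $g(G_\omega^jy)$ over independent Gaussian kicks of standard deviation at most $\ell$.

Replace the Gaussians one at a time by their truncations. In each error term, the operators to the left contract $L^\infty$, and those to the right have total norm at most $C^j\le C\ell^{-C}$ on $\mathcal B$. The total error in $L^\infty$ is therefore at most $C\ell\|g\|$.

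A shift of the segment by $b$, with $|b|\le\delta_1/2$, can be added to $\omega_0$. Every moment of $\eta/(\ell+|b|)$ is then bounded. Averaging (15) gives, with $\xi=(\ell+|b|)S_j$,
$$\left|\int\bigl[w(x+b+\delta se_0/S_j)-g(W_0(s))\bigr]\varphi(s)\,ds\right|\le C\xi(1+\xi)^C\|g\|\,|\varphi|_*. \tag{16}$$
By density, this holds for every $g\in\mathcal B$.

### E. The two bounds

Fix a test function $\varphi\ge0$ with $\int\varphi=1$, and write $\tau=\tau_\ell(x)$.

*Upper bound.* If $n<\tau$, then $|u(x)|\le\|\theta\|_\infty\le Ca(0)$. Otherwise take $j=\tau$, $g=\theta_{n-j}$ and $\epsilon'=\ell^2/2$, so that $u=H_{\ell^2/2}w$. Let $h$ be the planar kernel of this last operator. Translation invariance gives
$$u(x)=\int_{\mathbb R^2}db\int w(x+b+\delta se_0/S_j)\,\varphi_b(s)\,ds,\qquad \varphi_b(s)=\varphi(s)\,h(b+\delta se_0/S_j).$$
Since $\ell S_j\asymp1$, we have $|\varphi_b|_*\le C\ell^{-2}e^{-c|b|^2/\ell^2}$.

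By (16) and (b), the inner integral is at most $C(1+|b|/\ell)^C\|g\|\,|\varphi_b|_*$ when $|b|\le\delta_1/2$. For larger $b$, the same bound follows from the crude estimate $\|w\|_\infty\le C\ell^{-C}\|g\|$. Integration over $b$ gives $|u(x)|\le C\|g\|\le Ca(n-\tau)$.

*Lower bound.* We choose a large constant $N$, and then a large constant $J$. If $n\le N$ or $\tau\le J$, the claim follows from (13), because $u^*\ge c\int|u|\ge c\,a(n)$. Otherwise set
$$j=\min(n-N,\tau-J),\qquad m=n-j-N,\qquad f=\theta_m.$$
Then $m$ differs from $(n-\tau)_+$ by at most $N+J$. By (13), it suffices to show that $u^*(x)\ge c\|f\|$.

Again by (13), some Fourier mode $\psi$ with $|k|\le k_0$ has $|\int f\psi|\ge c_0\|f\|$, where $c_0$ does not depend on $N$ or $J$. Put $\varphi_N=\varphi\cdot(\psi\circ G^N\circ W_0)$. Then $|\varphi_N|=\varphi$ and $|\varphi_N|_*\le C_N$. Facts (a)–(c) give
$$\int(U^Nf)(W_0)\,\varphi_N\,ds=\int\bigl(U^N(f\psi)\bigr)(W_0)\,\varphi\,ds=\int f\psi+O(e^{-cN}\|f\|).$$
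Thus every standard curve detects the large-scale field, and no cancellation can hide it. Fix $N$ so that the error is below $c_0\|f\|/4$.

By (d), replacing $U^Nf$ with $g=T^Nf$ costs at most $C_N\ell\|f\|$. Apply (16) with $\epsilon'=\ell^2$, so that $w=u$. For $|b|\le\kappa/S_j$ we have $c\ell\le\xi\le\kappa+C\nu^{-J}$. With $\kappa$ small and $J$ large, it follows that
$$\int|u(x+b+\delta se_0/S_j)|\,\varphi(s)\,ds\ge\tfrac12c_0\|f\|.$$
Average over these $b$. All the points involved lie within $(\kappa+\delta)/S_j$ of $x$, so
$$u^*(x)\ge\frac{c_0\kappa^2}{2(\kappa+\delta)^2}\|f\|.$$
This completes the proof of the theorem.

## IV. The Superexponential Phase

We next find the distribution of $\tau_\ell$. Take a Markov partition for $G$, and let $m_p$ be the Gibbs measure of $-(1+p)\log S_1$. The measure $m_0$ is area. On a cylinder $\mathcal C$ of length $j$, the stretching $S_j$ varies by a bounded factor, and
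$$m_p(\mathcal C)\asymp e^{j\Gamma(p)}S_j^{-1-p},$$
locally uniformly in $p$ [18].

Follow each itinerary to the first cylinder on which $\sup S_j\ge1/\ell$. These cylinders partition the torus up to null sets. On each of them $S_j\asymp1/\ell$, so $|\tau_\ell-j|\le C$ by (3). Summing their $m_p$-measures gives $1\asymp\ell^p\int e^{\Gamma(p)\tau_\ell}dx$. With $L=\log\ell^{-1}$, this reads
$$\int e^{\gamma\tau_\ell}\,dx\asymp e^{LZ(\gamma)}. \tag{17}$$
Let $\mathbb E_\gamma$ denote the average with weight proportional to $e^{\gamma\tau_\ell}$. Chebyshev's inequality and (17) at nearby values of $\gamma$ show that, under this weight, $\tau_\ell/L\to Z'(\gamma)$ in probability. The convergence is locally uniform in $\gamma$.

*If $F$ has a resonance, then $Z''>0$ everywhere.* To see this, we use the determinant
$$d_F(z)=\exp\Bigl(-\sum_{n\ge1}\frac{z^n}n\sum_{F^nx=x}|\det(1-DF^n(x))|^{-1}\Bigr). \tag{18}$$
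It is entire, and its zeros are $1$ and the reciprocals of the resonances, with multiplicity [19].

If $\Gamma''$ vanished somewhere, $\log S_1$ would be cohomologous to a constant [18]. Since $\Gamma(0)=0$, that constant would be the topological entropy. Every periodic orbit would then have the same multipliers as for the linear map to which $F$ is topologically conjugate. Indeed, the entropy and area preservation fix their moduli, and the conjugacy fixes their signs. Each inner sum in (18) would equal $1$, giving $d_F(z)=1-z$ and no resonance.

Suppose now that $\theta$ excites a leading resonance. For each small $\kappa>0$, and all sufficiently small $\epsilon$,
$$ce^{-(\alpha+\kappa)m}\le a(m)\le Ce^{-(\alpha-\kappa)m}. \tag{19}$$
The lower bound is (13) with $\rho=e^{-\alpha-\kappa}$. For the upper bound, integrate the resolvent around $|z|=e^{-\alpha+\kappa}$. Only the simple eigenvalue $1$ lies outside, and $\theta$ has zero mean.

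By (8), it remains to estimate integrals of the following form. For $0\le\gamma\le\bar\gamma$, Eq. (17) gives
$$\int e^{-\bar\gamma(n-\tau_\ell)_+}dx\asymp e^{-\gamma n+LZ(\gamma)}\;\mathbb E_\gamma\,e^{-(\bar\gamma-\gamma)(n-\tau_\ell)_+-\gamma(\tau_\ell-n)_+}. \tag{20}$$
The last factor is at most one. Let $\ell\to0$ with $n/L\to t$. There are three cases.

- If $t<Z'(0)$, take $\gamma=0$. The factor tends to one.
- If $Z'(0)\le t\le Z'(\bar\gamma)$, choose $\gamma$ with $Z'(\gamma)=t$. The factor is $e^{-o(L)}$.
- If $t>Z'(\bar\gamma)$, take $\gamma=\bar\gamma$. The factor again tends to one.

In each case $\gamma$ maximizes $\gamma t-Z(\gamma)$ on $[0,\bar\gamma]$. Taking $\bar\gamma=q(\alpha\pm\kappa)$ and letting $\kappa\to0$ proves the decay law
$$\boxed{\;-\frac1L\log\int|u|^q\,dx\;\longrightarrow\;\max_{0\le\gamma\le q\alpha}\bigl[\gamma t-Z(\gamma)\bigr].\;} \tag{21}$$

For the variance, the limit vanishes for $t\le1/\chi$ and is linear for $t\ge Z'(2\alpha)$. In between it is strictly convex, which is the sense in which the decay is superexponential. This gives the times (9), and
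$$n_2-n_1=\tfrac12\bigl[Z'(2\alpha)-Z'(0)\bigr]\log\epsilon^{-1}. \tag{22}$$
The coefficient is strictly positive, however slowly the eigenfunction decays.

## V. The Exponential Phase

In the last phase we can keep the full precision of the theorem. Suppose that the leading resonances are simple and that $\theta$ excites each of them. By (e), they continue to simple eigenvalues $\lambda_i(\epsilon)$ with uniformly bounded projectors $\Pi_i$, and $\|\Pi_i\theta\|\ge c$. Contour integration gives
$$\theta_m=\sum_i\lambda_i(\epsilon)^m\,\Pi_i\theta+O(\rho_1^m)\quad\text{in }\mathcal B,$$
for some $\rho_1<\mu$.

Let $\mu_\epsilon=\max_i|\lambda_i(\epsilon)|$. The expansion bounds $\|\theta_m\|$ above by $C\mu_\epsilon^m$, and applying each $\Pi_i$ bounds it below by $c\mu_\epsilon^m$. Hence $a(m)\asymp\mu_\epsilon^m$, and for every $n\ge0$,
$$\sigma^{(n)}\asymp\int\mu_\epsilon^{\,2(n-\tau_{\sqrt\epsilon}(x))_+}\,dx. \tag{23}$$

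Applying (e) to the contour integrals for $\Pi_i$ and $\lambda_i\Pi_i$ gives $\mu_\epsilon=\mu+O(\epsilon^c)$. Now use (20) with $\gamma=\bar\gamma=-2\log\mu_\epsilon$, for which $LZ(\gamma)=LZ(2\alpha)+o(1)$. For any fixed $\kappa>0$ and small $\epsilon$, we obtain
$$\sigma^{(n)}\asymp\epsilon^{-\zeta}\mu_\epsilon^{2n}\quad\text{for all }n\ge(1+\kappa)n_2,\qquad \zeta=\tfrac12Z(2\alpha). \tag{24}$$
This identifies the exact power of the diffusivity in front of the exponential.

## VI. Variance Spectrum of the Eigenfunction

Fix $\rho\in(0,1)$, and let $T\phi=\lambda\phi$ with $\rho\le|\lambda|<1$ and $\epsilon$ small. The eigenvalue need not be leading or simple. For $\epsilon=0$, we take $\phi$ to be a resonant distribution in $\mathcal B$.

The sequence $\theta_m=\lambda^m\phi$ satisfies $\|\theta_m\|\le\rho^{-N}\|\theta_{m+N}\|$, which replaces (14). The rest of Section III therefore applies for $n\ge\max\tau_\ell$, with constants independent of $\phi$. Normalize $a(0)=1$, write $\alpha_\lambda=-\log|\lambda|$, and cancel $|\lambda|^{qn}$ in (8). By (17),
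$$\int|H_{r^2}\phi|^q\,dx\asymp\ell^{-Z(q\alpha_\lambda)}. \tag{25}$$

Take $q=2$, $r=1/R$ and $\zeta_\lambda=Z(2\alpha_\lambda)/2$. Then
$$E(R):=\sum_ke^{-2|k|^2/R^2}|\hat\phi(k)|^2\asymp R^{2\zeta_\lambda},\qquad 2\le R\le\epsilon^{-1/2}.$$
For any $B>1$, comparison of the weights gives
$$E(R/B)-e^{-2(B^2-1)}E(R)\le\sum_{|k|\le R}|\hat\phi(k)|^2\le e^2E(R).$$
Choosing $B$ large, we obtain the cumulative spectrum
$$\sum_{|k|\le R}|\hat\phi(k)|^2\asymp R^{2\zeta_\lambda},\qquad C\le R\le\epsilon^{-1/2}. \tag{26}$$
For $\epsilon=0$, this shows that a resonant distribution lies in the Sobolev space $H^{-s}$ exactly when $s>\zeta_\lambda$.

A cascade with uniform stretching would give the exponent $\alpha_\lambda/\chi$. By strict convexity, $\zeta_\lambda$ is always larger. Strict convexity also makes each of these eigenfunctions intermittent, since (25) gives
$$\frac{\int|\phi|^4}{\left(\int|\phi|^2\right)^2}\asymp\epsilon^{-[Z(4\alpha_\lambda)-2Z(2\alpha_\lambda)]/2}\longrightarrow\infty\quad\text{as }\epsilon\to0. \tag{27}$$

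## VII. The Perturbed Cat Map

For $|K|<1$, the derivative of the map (2) has positive entries and determinant one, so the map is Anosov. Its only fixed point is the origin, where $|\det(1-DF)|=1+K$.

For analytic maps, the determinant (18) has order zero [20, Theorem 4]. By Hadamard's factorization, the resonances therefore sum to
$$\frac1{1+K}-1=-\frac K{1+K}.$$
A resonance thus exists for every $0<|K|<1$, and the preceding results apply throughout this range. We now evaluate the constants for small $K>0$.

### A. The decay factor

In the coordinates $X=x_1$, $Y=x_1-x_2$, the inverse map is
$$G(X,Y)=\Bigl(Y,\;3Y-X+\frac K{2\pi}\sin2\pi Y\Bigr).$$
As in Ref. [13], we weight the Fourier modes anisotropically. For integers $(a,b)\ne(0,0)$, put
$$[a,b]=K^{|a|-|b|}e^{2\pi i(bY-aX)}.$$
In this subsection $a,b,c$ are integer indices. The generating function of the Bessel functions gives
$$U[a,b]=\sum_cK^{|a|+|c|-2|b|}J_m(bK)\,[b,c],\qquad m=a+c-3b. \tag{28}$$

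Each entry has order $d=|m|+|a|+|c|-2|b|$ in $K$. The triangle inequality gives $d\ge|b|$, and hence $4d\ge|a|+|b|+|c|\ge1$. For complex $|K|\le1$, the Bessel series gives $|J_m(bK)|\le|K|^{|m|}e^{2|b|}$, so the entry is at most $(e^2|K|)^d$. It follows that
$$K^{-1}U=M_0+KM_1+\cdots$$
is an analytic family of compact operators on the summable coefficient sequences, near $K=0$.

The resolvents of $U$ on this space and on $\mathcal B$ have the same Fourier matrix elements. In both spaces trigonometric polynomials are dense and Fourier coefficients separate points. The nonzero eigenvalues of (28) are therefore the resonances, with their multiplicities.

The operator commutes with $[a,b]\mapsto[-a,-b]$. In the even and odd sectors we may identify $[-a,-b]=\pm[a,b]$. The nonzero entries with $d=1$ then have $b=1$ and $a,c\ge0\ge m$, and they equal $(-\frac12)^{|m|}/|m|!$.

The only closed path among these entries is the loop at $[1,1]$. In each sector, the only nonzero eigenvalue of $M_0$ is thus $-\frac12$, and it is simple. Its right and left eigenvectors are
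$$v_R=[1,1]-\tfrac14[1,0]-2[1,2],\qquad v_L=[1,1]'-\tfrac14[0,1]'-2[2,1]',$$
where primes denote the dual basis, and $v_Lv_R=1$.

Two entries contribute to $v_LM_1v_R$. The transition $[1,2]\to[2,1]$ has coefficient $\frac1{24}$, from $J_{-4}(2K)$. The transition $[1,0]\to[0,-1]=\pm[0,1]$ has coefficient $1$. First-order perturbation theory gives two simple resonances,
$$\lambda_\pm=-\frac K2+\Bigl(\frac16\pm\frac1{16}\Bigr)K^2+O(K^3), \tag{29}$$
and all the others are $o(K)$. The odd one leads:
$$\mu=\frac K2-\frac5{48}K^2+O(K^3). \tag{30}$$
The quadratic term is absent from the single-mode value $J_1(K)$. Since $v_L[1,1]\ne0$, the fields $\sin2\pi x_2$ and $e^{2\pi ix_2}$ excite $\lambda_-$, and they obey (23) and (24).

### B. The stretching statistics

Let $\Lambda=(3+\sqrt5)/2$. Along an orbit of $F$, the first coordinate satisfies
$$X_{n+1}+X_{n-1}=3X_n+\frac K{2\pi}\sin2\pi X_n\pmod 1.$$
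Write the conjugacy with the cat map as $X_n=(A^nz)_1+v(A^nz)$. Write $w(A^nz)=\delta X_{n-1}/\delta X_n$ for the ratio along a stable tangent vector. Then
$$v\circ A+v\circ A^{-1}-3v=\frac K{2\pi}\sin2\pi(z_1+v),\qquad w+\frac1{w\circ A}=3+K\cos2\pi(z_1+v).$$
At $K=0$ the solution is $v=0$, $w=\Lambda$. Both linearizations are invertible, by Neumann series, on Hölder functions of small exponent. The implicit function theorem shows that $v$ and $w$ are analytic in $K$ in that space. Under the conjugacy, $\log S_1$ and $\log w$ differ by a coboundary.

Expand $\log w=\log\Lambda+Kw_1+O(K^2)$. Then
$$\Lambda w_1-\Lambda^{-1}w_1\circ A=\cos2\pi z_1,$$
so $w_1$ is cohomologous to $\cos(2\pi z_1)/\sqrt5$. This function has mean zero and its iterates under $A$ are orthogonal. Its asymptotic variance is therefore $\frac1{10}$.

The pressure is analytic in the potential, and its second derivative is the asymptotic variance [18]. Hence $\chi=\log\Lambda+O(K^2)$, and uniformly for $0\le p\le C\log K^{-1}$,
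$$\Gamma'(p)=\log\Lambda+o(1),\qquad \Gamma''(p)=-\tfrac1{10}K^2(1+o(1)).$$
Using $Z''=-\Gamma''/\Gamma'^3$ and $\alpha=\log(2/K)+O(K)$ in (22) and (24), we find, as $K\to0$,
$$\frac{n_2-n_1}{\log\epsilon^{-1}}\sim\frac{K^2\log(2/K)}{10\log^3\Lambda},\qquad \zeta-\frac{\log\mu^{-1}}{\log\Lambda}\sim\frac{K^2\log^2(2/K)}{10\log^3\Lambda}. \tag{31}$$

## VIII. Discussion

The local and global descriptions of mixing govern different parts of the curve (21). The stretching statistics alone fix the onset of decay and the shape of the superexponential phase. The leading resonance fixes the slope at which that curve turns into its tangent line. The prefactor of the exponential and the spectrum of the eigenfunction depend on both, through the equation $\Gamma(2\zeta)=2\alpha$.

The decay factor $K/2$ and the exponent $\log\mu^{-1}/\log\Lambda$ of Thiffeault and Childress are confirmed at leading order. Their conclusions about the superexponential phase change when $\epsilon\to0$ at fixed $K$: that phase never disappears, and its duration grows like $\log\epsilon^{-1}$. The reason is that the delays $\tau_\ell$ of different fluid elements spread apart as $\ell$ decreases. At their value $K=10^{-3}$, the first expression in (31) is below $10^{-6}$, so this effect would not have been visible in their computation.

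Our constants depend on the map, and are not claimed to be uniform as $K\to0$. A field that excites only subleading resonances still obeys (7) and (8), but diffusion may feed a slower mode, so (19) need not hold. Fields that excite no resonance, which for the linear cat map means all fields, are not covered. Finally, the proof uses uniform hyperbolicity, and it does not reach the large-$K$ regime, where islands and tangencies can occur.
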